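\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\poly}{\mathrm{poly}}

\title{Polynomially Low Error PCPs with polyloglog $n$ Queries\\ via Three Axis-Parallel Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

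\begin{document}
\maketitle

\begin{abstract}
We give a short, elementary proof of a theorem of Dinur, Harsha and Kindler: NP has PCPs with logarithmic randomness, perfect completeness and soundness error $1/\poly(n)$ that read $\poly\log\log n$ symbols from an alphabet of size $n^{1/\poly\log\log n}$.

The verifier repeats a single five-query step $O(\log\log n)$ times. The step takes a system of linear equations about a trivariate polynomial of degree $h$ and, by restricting to three axis-parallel planes, produces a system about a trivariate polynomial of degree $O(h^{2/3})$. Its analysis uses only interpolation and counting, and is given in full. The proof needs no decodable PCPs, no composition theorem and no Hadamard code, and it imports neither a low degree test nor the PCP Theorem. Beyond textbook algebra, it relies on the NP-completeness of 1-in-3 SAT and on error reduction by expander walks.
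\end{abstract}

\section{Introduction}

A probabilistically checkable proof (PCP) lets a randomized verifier test a claim after looking at very few symbols of a purported proof. This paper is about verifiers whose chance of being fooled is polynomially small.

\begin{definition}[PCP verifier]\label{def:pcp}
A PCP verifier for a language $L$, over an alphabet $\Sigma$, is a polynomial time algorithm that maps an input $x$ of length $n$ and a string of coins to $q$ positions in a proof $\Pi\in\Sigma^*$ and a predicate on $\Sigma^q$. It accepts if the symbols of $\Pi$ in those positions satisfy the predicate.
\begin{itemize}
\item It has \emph{perfect completeness} if for each $x\in L$ some proof is always accepted.
\item It has \emph{soundness error} $\delta$ if for each $x\notin L$ no proof is accepted with probability above $\delta$.
\end{itemize}
\end{definition}

With $O(\log n)$ coins, the PCP Theorem~\cite{AS,ALMSS} gives constant error with constantly many queries, and repeating its verifier gives error $1/\poly(n)$ with $O(\log n)$ queries. The sliding scale conjecture of Bellare, Goldwasser, Lund and Russell~\cite{BGLR} predicts that, over an alphabet of size $\poly(1/\delta)$, constantly many queries suffice for every $\delta\ge1/\poly(n)$. Following Raz and Safra~\cite{RS} and Arora and Sudan~\cite{ASu}, Dinur et al.~\cite{DFKRS} proved this for $\delta\ge 2^{-(\log n)^{1-\varepsilon}}$, with any fixed $\varepsilon>0$. For polynomially small error, Dinur, Harsha and Kindler~\cite{DHK} brought the number of queries down to $\poly\log\log n$. We reprove their theorem, in the following explicit form.

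\begin{maintheorem}\label{thm:main}
Fix constants $\kappa>0$ and $\gamma\ge0$. Each language in NP has a PCP verifier with $O(\log n)$ coins, perfect completeness and soundness error $n^{-\kappa}$, which makes $O((\log\log n)^{2+\gamma})$ queries over an alphabet of size at most $n^{1/(\log\log n)^{\gamma}}$.
\end{maintheorem}

Any $\gamma>0$ gives the main theorem of~\cite{DHK}. To our knowledge, theirs is the only previous proof. It defines decodable PCPs with distributional soundness and proves a composition theorem for them. It then builds two such PCPs, from the Reed--Muller and Hadamard codes, and composes them in three stages. The soundness of these two rests on a manifold-versus-point low degree test and a subspace-versus-point linearity test, both quoted from~\cite{MR}. We replace all of this, the quoted tests included, by one reduction (Theorem~\ref{thm:reduce}) and one counting lemma (Lemma~\ref{lem:planes}).

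\subsection*{Constrained Tables and Degree Reduction}

We describe the PCP as a conversation in which the prover writes tables and the verifier answers with random coins. If only $O(\log n)$ coins are tossed in total, the prover's entire strategy has polynomial size and can serve as the proof.

Between rounds, the state of the conversation is a \emph{constrained table}: a function $f$ on a grid $S^3\subseteq\F^3$ together with a system of linear equations. The prover asserts that $f$ is the table of a polynomial $P(X,Y,Z)$, of degree less than $h$ in each variable, whose coefficients solve the system. A round replaces this assertion by one of the same form with a smaller $h$. Three choices keep the round simple.

\paragraph{Linear equations.} The only nonlinear check occurs at the very start. After that, every check the verifier would like to perform is linear, so it is simply written into the next system of equations. No verifier is ever converted into a circuit.

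\paragraph{Large grids in three dimensions.} The side of the grid is a large power of the degree. In this regime the low degree test that we need has a half-page proof, even for very small agreement.

\paragraph{One field, shrinking grids.} Axis-parallel planes make sense for an arbitrary set $S\subseteq\F$. We can thus keep one field of size $\poly(n)$, and let $S$ shrink with $h$. The cost in coins depends on $|S|$ and not on $|\F|$.

\subsection*{Proof Overview}

Let $1/T$ be roughly the error allowed in a round, and take $|S|=(hT)^7$. The verifier merges the equations into one, and a single step of sumcheck turns that one into an equation about a plane $X=a$. The prover then packs the sumcheck polynomial and the restrictions of $P$ to random planes $X=a$, $Y=b$, $Z=c$ into a new polynomial $P'$. There are $O(h^2)$ coefficients to store, so $P'$ has degree $O(h^{2/3})$. The verifier reads five table entries and writes down equations for $P'$.

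A round costs $O(\log h+\log T)$ coins and adds $9/T$ to the error. As $\log h$ decays geometrically, after $O(\log\log n)$ rounds the polynomial has constant size and can be read in full. The total number of coins is $O(\log n+\log T\cdot\log\log n)$, so we can afford $T=n^{\Theta(1/\log\log n)}$. Finally, as in~\cite{DHK}, randomness-efficient repetition makes the error polynomially small.

\subsection*{Further Background}

Most of the individual moves in the proof are known. Conversations of the above kind are the interactive oracle proofs (IOPs) of~\cite{BCS,RRR}, and we analyze them round by round as in~\cite{CCH}. Sumcheck is due to Lund, Fortnow, Karloff and Nisan~\cite{LFKN}. Re-encoding data during an IOP is the code switching of Ron-Zewi and Rothblum~\cite{RR}, and a recursion that carries constraints along with a codeword appears in WHIR~\cite{WHIR}. Recursions of depth $\log\log n$ were used for PCPs by Dinur and Reingold~\cite{DR} and, with tensor codes, by Meir~\cite{Meir}. To keep the errors additive, we single out one member of a list of codewords by its value at a random point. This is the idea behind the consistency query and distributional soundness in~\cite{DHK}, and behind out-of-domain sampling in~\cite{BGKS}.

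Axis-parallel plane tests for tensor codes are studied in~\cite{BS,CMS}. Our proof of Lemma~\ref{lem:planes} uses the observation of Raz and Safra~\cite{RS} that two planes consistent with a third are usually consistent with each other, followed by an interpolation argument in the style of Babai, Fortnow and Lund~\cite{BFL}.

The closest constructions to ours are the IOPs of Arnon, Chiesa and Yogev~\cite{ACY} and of Minzer and Zheng~\cite{MZ}. Both reach error $1/n$ with $O(\log\log n)$ rounds and queries by repeatedly lowering a degree, and the latter also restricts trivariate polynomials to planes. These results are for the interactive model, and their analyses use substantial outside theorems: proximity gaps for Reed--Solomon codes~\cite{BCIKS} and, in~\cite{MZ}, the line-versus-point test. What is new here is a round that needs no such theorem and is cheap enough in coins to yield a PCP of polynomial size.

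\subsection*{Further Discussion}

Amireddy, Behera, Srinivasan, Sudan and Willumsgaard~\cite{ABSSW} recently proved the basic PCP Theorem without composition. Their verifier has constant soundness error, so repeating it to reach error $1/n$ takes $\Theta(\log n)$ queries.

The framework of~\cite{DHK} gives more than its main theorem. It provides a general composition theorem, and it rederives the constant-query result of~\cite{DFKRS}. We do not reprove those statements.

\subsection*{Organization}

Notation and standard facts are in \S\ref{sec:prelim}, and constrained tables are defined in \S\ref{sec:defs}. The degree reduction is stated and proved in \S\ref{sec:reduce}. In \S\ref{sec:main} we iterate it to obtain the Main Theorem. The three planes lemma, on which the reduction relies, is proved in \S\ref{sec:planes}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are to base $2$, and random choices are uniform and independent. We fix two powers of two, $T\ge2$ and $H\ge16$, and a prime field $\F$ with $|\F|>(HT)^7$. Their values are chosen in \S\ref{sec:main}. An \emph{order} is a power of two $h$ with $16\le h\le H$. For each order let
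\[
S_h=\{1,2,\dots,(hT)^7\}\subseteq\F,\qquad
\cP_h=\{P\in\F[X,Y,Z]:\ \deg_XP,\ \deg_YP,\ \deg_ZP<h\}.
\]
When $h$ is understood we write $S=S_h$ and $M=|S|=(hT)^7$. Sampling an element of $S$ takes exactly $7\log(hT)$ coins.

The space $\cP_h$ has dimension $h^3$, so one of its elements can store a tuple of polynomials with prescribed degree bounds and at most $h^3$ coefficients in total. To \emph{pack} such a tuple, list its coefficients in a fixed order, pad with zeros, and use the result as the coefficient vector of $P\in\cP_h$. Conversely, any $P\in\cP_h$ \emph{unpacks} to a tuple obeying the degree bounds, by ignoring the padding positions. Unpacking is linear, so a linear equation on the tuple is a linear equation on $P$.

\subsection{Lists of Polynomials}

The \emph{agreement} of two functions on $S^k$ is the fraction of points at which they are equal. By the Schwartz--Zippel lemma, distinct polynomials of total degree at most $d$ have agreement at most $d/M$. The following is a weak form of the Johnson bound.

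\begin{claim}\label{clm:johnson}
Let $K\le T^3$ be a positive integer. For any function $S^k\to\F$, fewer than $2K$ polynomials of total degree at most $3h$ have agreement at least $1/K$ with it.
\end{claim}
\begin{proof}
Suppose there are $2K$ such polynomials. By inclusion-exclusion, the union of their agreement sets has density at least
$2-\binom{2K}{2}\frac{3h}{M}\ge 2-\frac{6hT^6}{M}>1$, which is impossible.
\end{proof}

\begin{definition}[List of a table]
For $f:S_h^3\to\F$, let $\cL(f)$ be the set of all $P\in\cP_h$ whose agreement with $f$ is at least $T^{-3}$.
\end{definition}

\begin{claim}\label{clm:list}
We have $|\cL(f)|\le 2T^3$. With probability at least $1-1/T$ over $z\in S_h^3$, the members of $\cL(f)$ take pairwise distinct values at $z$.
\end{claim}
\begin{proof}
The size bound is Claim~\ref{clm:johnson}. There are at most $2T^6$ pairs of members, and each pair agrees at $z$ with probability at most $3h/M$. Finally, $6hT^6/M\le1/T$.
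\end{proof}

\subsection{Error Reduction}

\begin{fact}[Repetition along an expander walk]\label{fact:walk}
Suppose $L$ has a PCP verifier with $\rho$ coins, $q$ queries, perfect completeness and soundness error $\delta\le1/2$. For every integer $1\le t\le\poly(n)$, it has one over the same alphabet with $\rho+O(t\log(1/\delta))$ coins, $(t+1)q$ queries, perfect completeness and soundness error $(2\delta)^t$.
\end{fact}

This is standard, and we recall why. Adding a coin if needed, assume $\rho$ is even. The Margulis--Gabber--Galil graph on $2^\rho$ vertices is explicit and $8$-regular, and its nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8<1$ \cite[Theorem~8.2]{HLW}. In a power of this graph with exponent $O(\log(1/\delta))$, the bound drops to $\delta$. Run the verifier on each vertex of a random $t$-step walk in the power graph, and accept if all runs accept. The walk stays inside a given set of density at most $\delta$ with probability at most $(\delta+\delta)^t$ \cite[Theorem~3.6]{HLW}.

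\section{Oracle Protocols and Constrained Tables}\label{sec:defs}

\subsection{Oracle Protocols}

\begin{definition}[Oracle protocol]
An \emph{oracle protocol} is a sequence of moves, whose order and lengths are determined by the input. In a verifier move, fresh coins are tossed and shown to the prover. In a prover move, the prover writes a string over $\F$ of polynomial length. At the end, the verifier reads some of the written symbols, at positions that depend only on the input and the coins, and accepts or rejects. All of the verifier's computations take polynomial time.
\end{definition}

A prover strategy specifies each string as a function of the coins tossed before it. Completeness and soundness error are as in Definition~\ref{def:pcp}, with strategies in place of proofs. We will describe the verifier as reading symbols during the conversation. Its moves are only coin tosses, so this reading can always be postponed to the end.

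\begin{proposition}\label{prop:unroll}
An oracle protocol for $L$ with $O(\log n)$ coins in total gives a PCP verifier for $L$ over $\F$ with the same coins, number of queries, completeness and soundness error.
\end{proposition}
\begin{proof}
The proof has one block for each prover move and each outcome of the coins tossed before that move. The block holds the string written in that situation. Proofs thus have polynomial length, and they are exactly the prover strategies. The PCP verifier tosses all the coins at once and makes its queries in the blocks that they select.
\end{proof}

\subsection{Constrained Tables}

\begin{definition}[Constrained table]
A \emph{constrained table of order $h$} is a pair $(f,E)$, where $f:S_h^3\to\F$ and $E$ is a sequence of at most $h^3$ equations $\lambda_j(P)=v_j$. Here each $\lambda_j:\cP_h\to\F$ is linear and $v_j\in\F$. The pair is
\begin{itemize}
\item \emph{valid} if $f$ is the restriction to $S_h^3$ of some $P\in\cP_h$ that solves $E$;
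\item \emph{doomed} if no member of $\cL(f)$ solves $E$.
\end{itemize}
\end{definition}

In our protocols $f$ is a string that the prover has already written. The system $E$ is computed explicitly from the input, the coins and the symbols read so far, so both parties know it. An honest prover will keep the pair valid. A prover who starts with a doomed pair will, with high probability, end with one.

\section{Degree Reduction}\label{sec:reduce}

We now show how to pass from a constrained table to one of smaller order. We need two lemmas. The first moves a linear equation from the whole space to a plane, and is one round of sumcheck written in terms of coefficients.

\begin{lemma}[Sumcheck]\label{lem:sumcheck}
Let $\lambda:\cP_h\to\F$ be linear. For $a\in\F$ and a polynomial $A(Y,Z)$ of individual degrees less than $h$, put
\[
\lambda^{(a)}(A)=\sum_{i=0}^{h-1}a^{h-1-i}\,\lambda(X^iA).
\]
For every $P\in\cP_h$ there is a polynomial $s_P(X)$ of degree at most $2h-2$ whose coefficient of $X^{h-1}$ is $\lambda(P)$, and such that $s_P(a)=\lambda^{(a)}(P(a,Y,Z))$ for all $a\in\F$.
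\end{lemma}
\begin{proof}
Write $P=\sum_{j=0}^{h-1}X^jP_j(Y,Z)$ and set $s_P(X)=\sum_{i,j=0}^{h-1}\lambda(X^iP_j)\,X^{h-1-i+j}$. The coefficient of $X^{h-1}$ collects the terms with $i=j$, which sum to $\lambda(P)$. Substituting $a$ and summing over $j$ first gives the second property.
\end{proof}

The second lemma is our low degree test. Given $f:S^3\to\F$ and $a\in S$, let $\cA_a$ be the set of polynomials $A(Y,Z)$ of individual degrees less than $h$ whose agreement with $f(a,\cdot,\cdot)$ is at least $1/T$. In the same way, define sets $\cB_b$ of polynomials $B(X,Z)$ from $f(\cdot,b,\cdot)$, and sets $\cC_c$ of polynomials $C(X,Y)$ from $f(\cdot,\cdot,c)$. By Claim~\ref{clm:johnson}, each of these sets has at most $2T$ members.

\begin{lemma}[Three planes]\label{lem:planes}
Let $f:S^3\to\F$ be arbitrary. Call $(a,b,c)\in S^3$ \emph{exceptional} if there are $A\in\cA_a$, $B\in\cB_b$ and $C\in\cC_c$ satisfying the polynomial identities
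\begin{equation}\label{eq:fit}
A(b,Z)=B(a,Z)\qquad\text{and}\qquad A(Y,c)=C(a,Y),
\end{equation}
and yet $A\ne P(a,Y,Z)$ for every $P\in\cL(f)$. At most a $5/T$ fraction of $S^3$ is exceptional.
\end{lemma}

Lemma~\ref{lem:planes} is proved in \S\ref{sec:planes}.

\begin{theorem}[Degree Reduction Theorem]\label{thm:reduce}
Let $h=2^e$ be an order with $e\ge5$, and let $h'=2^{\lceil(2e+2)/3\rceil}$. There is a sequence of moves that turns a constrained table $(f,E)$ of order $h$ into a constrained table $(f',E')$ of order $h'$, using $O(\log h+\log T)$ coins and five queries, with the following properties.
\begin{description}
\item[Completeness:] If $(f,E)$ is valid, some strategy always makes $(f',E')$ valid.
\item[Soundness:] If $(f,E)$ is doomed, then for every strategy $(f',E')$ is doomed with probability at least $1-9/T$.
\end{description}
The query positions depend only on the coins, and $E'$ is computed in time $\poly(h,\log|\F|)$.
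\end{theorem}

\begin{proof}
Note that $16\le h'<h$ and $(h')^3\ge4h^2$. Consider tuples $(A,B,C,s)$ in which $A(Y,Z)$, $B(X,Z)$ and $C(X,Y)$ have individual degrees less than $h$, and $s(X)$ has degree at most $2h-2$. Such a tuple has $3h^2+2h-1\le(h')^3$ coefficients, so it can be packed into an element of $\cP_{h'}$. Let $E$ consist of the equations $\lambda_j(P)=v_j$ for $0\le j<k$, where $k\le h^3$.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
$\textsc{Reduce}(f,E)$:
\begin{enumerate}
\item The verifier picks $r\in S$. Let $\lambda=\sum_jr^j\lambda_j$ and $v=\sum_jr^jv_j$.
\item The prover writes $g:S\to\F$.
\item The verifier picks $(a,b,c)\in S^3$.
\item The prover writes $f':S_{h'}^3\to\F$.
\item The verifier picks $z\in S_{h'}^3$ and $(u,w)\in S^2$. It reads the five table entries that occur below, and forms the following system $E'$. The unknown is $P'\in\cP_{h'}$, and $(A,B,C,s)$ denotes the tuple to which $P'$ unpacks.
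\begin{itemize}
\item[(E1)] [Lines] $A(b,Z)=B(a,Z)$ and $A(Y,c)=C(a,Y)$.
\item[(E2)] [Sumcheck] The coefficient of $X^{h-1}$ in $s$ is $v$, and $s(a)=\lambda^{(a)}(A)$.
\item[(E3)] [Selection] $P'(z)=f'(z)$.
\item[(E4)] [Spot checks] $s(u)=g(u)$ and
\[
A(u,w)=f(a,u,w),\quad B(u,w)=f(u,b,w),\quad C(u,w)=f(u,w,c).
\]
\end{itemize}
\end{enumerate}
\end{minipage}}
\end{center}

Each identity in (E1) amounts to $h$ linear equations, so $E'$ has $2h+7\le(h')^3$ equations, all linear in $P'$. The verifier samples six elements of $S$ and three of $S_{h'}$. This gives the stated bounds on coins, queries and time.

\paragraph{Completeness.} Let $f$ be the table of a solution $P$ of $E$. Then $\lambda(P)=v$. The prover lets $g$ be the table of the polynomial $s_P$ of Lemma~\ref{lem:sumcheck}, and lets $f'$ be the table of the polynomial $P'$ that packs
\[
\bigl(P(a,Y,Z),\ P(X,b,Z),\ P(X,Y,c),\ s_P\bigr).
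\]
This $P'$ satisfies (E2) by Lemma~\ref{lem:sumcheck}, and the other equations by construction.

\paragraph{Soundness.} Let $(f,E)$ be doomed, and fix a strategy. We reveal the random choices in the order $r$, $(a,b,c)$, $z$, $(u,w)$, and discard an unlikely event at each stage.

\medskip\noindent\emph{Choice of $r$.} Each $P\in\cL(f)$ violates an equation of $E$. Hence $\sum_jr^j(\lambda_j(P)-v_j)$ is a nonzero polynomial in $r$ of degree less than $h^3$. Except with probability $2T^3h^3/M\le1/T$, we therefore have
\begin{equation}\label{eq:r}
\lambda(P)\ne v\qquad\text{for all }P\in\cL(f).
\end{equation}
Fix such an $r$. This fixes $g$ and the polynomials $s_P$.

\medskip\noindent\emph{Choice of $(a,b,c)$.} Let $\cG$ be the set of polynomials $s$ of degree at most $2h-2$ that have agreement at least $1/T$ with $g$ and whose coefficient of $X^{h-1}$ is $v$. Claim~\ref{clm:johnson} gives $|\cG|\le2T$. For $s\in\cG$ and $P\in\cL(f)$, the polynomials $s$ and $s_P$ differ in their coefficient of $X^{h-1}$, by~\eqref{eq:r}. So, except with probability $2T\cdot2T^3\cdot2h/M\le1/T$,
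\begin{equation}\label{eq:a}
s(a)\ne s_P(a)\qquad\text{for all }s\in\cG\text{ and }P\in\cL(f).
\end{equation}
By Lemma~\ref{lem:planes}, the point $(a,b,c)$ is exceptional with probability at most $5/T$. Fix a non-exceptional point for which \eqref{eq:a} holds. This fixes $f'$.

\medskip\noindent\emph{Choice of $z$.} Apply Claim~\ref{clm:list} at order $h'$. Except with probability $1/T$, at most one member of $\cL(f')$ satisfies (E3). Fix such a $z$. The equations (E1)--(E3) are now determined. If no member of $\cL(f')$ satisfies them all, then $(f',E')$ is doomed. Otherwise exactly one member $P'$ does, and it does not depend on $(u,w)$. Let it unpack to $(A,B,C,s)$.

\medskip\noindent\emph{Choice of $(u,w)$.} Suppose that $P'$ satisfies (E4) with probability at least $1/T$. Then each of the four equations in (E4) holds with at least this probability. It follows that $A\in\cA_a$, $B\in\cB_b$, $C\in\cC_c$ and, using the first half of (E2), $s\in\cG$. Since (E1) holds and $(a,b,c)$ is not exceptional, $A=P(a,Y,Z)$ for some $P\in\cL(f)$. The second half of (E2) and Lemma~\ref{lem:sumcheck} now give
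\[
s(a)=\lambda^{(a)}(A)=s_P(a),
\]
contradicting~\eqref{eq:a}. Thus $P'$ satisfies (E4) with probability less than $1/T$. When it does not satisfy (E4), the pair $(f',E')$ is doomed.

\medskip
The discarded events have total probability at most $(1+1+5+1+1)/T=9/T$.
\end{proof}

\begin{remark}
Without (E3), the last stage would need a union bound over $\cL(f')$, which is too large for an error of $1/T$ per member. One would have to choose a much larger $T$ at order $h$ than at order $h'$, and this loss would compound over the rounds. The same obstacle is what led to distributional soundness in~\cite{DHK}. Here it is removed by one linear equation.
\end{remark}

\section{Proof of Main Theorem}\label{sec:main}

\begin{theorem}[Basic verifier]\label{thm:basic}
Let $L\in\mathrm{NP}$, and let $T=T(n)$ be a power of two with $2\le T\le n$, computable in time $\poly(n)$. Then $L$ has a PCP verifier over a prime field of size $\poly(n)$ with
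\begin{itemize}
\item $O(\log n+\log T\cdot\log\log n)$ coins,
\item $O(\log\log n)$ queries,
\item perfect completeness, and
\item soundness error $O(\log\log n)/T$,
\end{itemize}
provided that $\log T=O(\log n/\log\log n)$, so that the number of coins is $O(\log n)$.
\end{theorem}

\subsection{Building Blocks}

We need a way to produce the first constrained table and a way to check the last one. An instance of \emph{1-in-3 SAT} is a collection of triples of Boolean variables. It is satisfiable if some assignment gives the value $1$ to exactly one variable in each triple. This problem is NP-complete~\cite{Sch}.

\begin{lemma}[First step]\label{lem:first}
Given an instance of 1-in-3 SAT with variables $x_1,\dots,x_H$ and at most $H$ triples, there is a sequence of moves with $O(\log H+\log T)$ coins and one query that produces a constrained table of order $H$. If the instance is satisfiable, some strategy always makes it valid. If not, then for every strategy it is doomed with probability at least $1-1/T$.
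\end{lemma}
\begin{proof}
Let elements of $\cP_H$ unpack to pairs $(U,W)$ of univariate polynomials with $\deg U\le H-1$ and $\deg W\le2H-2$. The prover writes $f:S_H^3\to\F$. The verifier picks $t\in S_H$. The prover then writes one element $\alpha\in\F$, which the verifier reads. The system $E$ consists of
\begin{gather}
W(i)=U(i)\ \text{ for }1\le i\le H,\qquad U(i)+U(j)+U(k)=1\ \text{ for each triple }\{x_i,x_j,x_k\},\label{eq:sat}\\
U(t)=\alpha,\qquad W(t)=\alpha^2.\label{eq:square}
\end{gather}
These are at most $2H+2\le H^3$ equations, all linear in $(U,W)$.

Given a satisfying assignment, the prover interpolates $U$ so that $U(i)=x_i$, writes the table of the polynomial that packs $(U,U^2)$, and answers $\alpha=U(t)$. The resulting pair is valid.

Now let the instance be unsatisfiable. If $(U,W)$ solves~\eqref{eq:sat}, then $W\ne U^2$. Indeed, otherwise every $U(i)$ would lie in $\{0,1\}$, and as $\F$ has characteristic greater than $3$, these values would form a satisfying assignment. On the other hand, \eqref{eq:square} forces $W(t)=U(t)^2$, whatever $\alpha$ is. The list $\cL(f)$ is fixed before $t$ is chosen. So some member of it solves $E$ with probability at most $2T^3\cdot2H/(HT)^7\le1/T$.
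\end{proof}

\begin{lemma}[Last step]\label{lem:last}
A constrained table $(f,E)$ of order $16$ can be checked with $O(\log T)$ coins and $O(1)$ queries. If it is valid, some strategy is always accepted. If it is doomed, every strategy is accepted with probability at most $1/T$.
\end{lemma}
\begin{proof}
The prover writes the $16^3$ coefficients of a polynomial $P\in\cP_{16}$. The verifier reads all of them, picks $z\in S_{16}^3$, and accepts if $P$ solves $E$ and $P(z)=f(z)$. Completeness is immediate. If the pair is doomed and $P$ solves $E$, then $P\notin\cL(f)$, so $P(z)=f(z)$ with probability less than $T^{-3}$.
\end{proof}

\subsection{Putting It Together}

We may assume that $n$ is large, since finitely many inputs can be decided without reading a proof.

\begin{proof}[Proof of Theorem~\ref{thm:basic}]
Reduce $L$ to 1-in-3 SAT. Let $H=\poly(n)$ be a power of two, at least $16$, that bounds the numbers of variables and triples on inputs of length $n$. Add unused variables so that there are exactly $H$. Let $|\F|$ be the least prime above $(HT)^7$. By Bertrand's postulate it is $\poly(n)$, so it can be found by trial division in polynomial time.

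The protocol starts with Lemma~\ref{lem:first}, applies Theorem~\ref{thm:reduce} until the order is $16$, and ends with Lemma~\ref{lem:last}. Let the successive orders be $2^{e_0}=H,\ 2^{e_1},\dots,2^{e_m}=16$. Since $e_{i+1}=\lceil(2e_i+2)/3\rceil\le(2e_i+4)/3$, we have
\[
e_{i+1}-4\le\tfrac23(e_i-4).
\]
The $e_i$ are integers, so $m=O(\log e_0)=O(\log\log n)$. Also $\sum_{i=0}^me_i\le3e_0+4(m+1)=O(\log n)$.

The number of coins is thus $O\bigl(\sum_{i=0}^m(e_i+\log T)\bigr)=O(\log n+\log T\cdot\log\log n)$. There are $5m+O(1)$ queries, at positions that depend only on the coins. All strings have polynomial length, and the verifier runs in polynomial time.

If the input is in $L$, the prover can keep every constrained table valid and is always accepted. If it is not, acceptance requires one of the following events: the first table is not doomed, some reduction turns a doomed table into one that is not doomed, or the last step accepts a doomed table. Their total probability is at most $(9m+2)/T$. Proposition~\ref{prop:unroll} turns the protocol into a PCP.
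\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:main}]
Let $\ell=\lceil\log\log n\rceil$, and apply Theorem~\ref{thm:basic} with $T=2^{\lceil2(\log n)/\ell\rceil}$. The verifier uses $O(\log n)$ coins and $O(\ell)$ queries. Its error is $O(\ell)\cdot n^{-2/\ell}$, which for large $n$ is at most $\delta=\frac12n^{-1/\ell}$.

Next apply Fact~\ref{fact:walk} with $t=\lceil\kappa\ell\rceil$. The error becomes $(2\delta)^t\le n^{-\kappa}$, the number of coins grows by $O(t\log(1/\delta))=O(\log n)$, and the verifier reads $O(\ell^2)$ elements of $\F$.

Finally, an element of $\F$ has $O(\log n)$ bits. Write it as $O(\ell^\gamma)$ symbols of $\lfloor(\log n)/(\log\log n)^\gamma\rfloor$ bits each. To read an element, the verifier reads all of its symbols and interprets them as an integer modulo $|\F|$. Every proof over the new alphabet then represents a proof over $\F$, and every proof over $\F$ can be represented, so completeness and soundness are unchanged. There are $O(\ell^{2+\gamma})$ queries, and the alphabet has size at most $n^{1/(\log\log n)^\gamma}$.
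\end{proof}

\section{Proof of the Three Planes Lemma}\label{sec:planes}

It remains to prove Lemma~\ref{lem:planes}. The idea is that a polynomial $A$ on the plane $X=a$ either matches few planes in one of the other two directions, and then it rarely matters, or matches many in both. In the second case we interpolate through $h$ matching planes $Y=b$, and use the matching planes $Z=c$ to show that the result lies in $\cL(f)$.

\begin{proof}[Proof of Lemma~\ref{lem:planes}]
Recall that $M=|S|=(hT)^7$, and that each of the sets $\cA_a,\cB_b,\cC_c$ has at most $2T$ members.

\paragraph{Collisions.} Call $(a,b,c)\in S^3$ a \emph{collision} if there are $B\in\cB_b$ and $C\in\cC_c$ such that $B(X,c)$ and $C(X,b)$ are different polynomials but take the same value at $X=a$. For each $(b,c)$ there are at most $4T^2$ pairs $(B,C)$, and each accounts for fewer than $h$ values of $a$. So a plane $\{a\}\times S^2$ contains at most $4hT^2M$ collisions on average. Call $a$ \emph{crowded} if its plane contains more than $4hT^3M$. By Markov's inequality, at most a $1/T$ fraction of the $a\in S$ are crowded.

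Fix an $a$ that is not crowded. For $A\in\cA_a$ define
\begin{align*}
I_A&=\{b\in S:\ A(b,Z)=B(a,Z)\text{ for some }B\in\cB_b\},\\
J_A&=\{c\in S:\ A(Y,c)=C(a,Y)\text{ for some }C\in\cC_c\}.
\end{align*}
Call $A$ \emph{rich} if $I_A$ and $J_A$ both have size at least $2M/T^2$.

\paragraph{Rich polynomials extend.} We show that each rich $A$ equals $P(a,Y,Z)$ for some $P\in\cL(f)$. The lines $\{a\}\times\{b\}\times S$ with $b\in I_A$ are disjoint, and there are at least $2M/T^2\ge h$ of them. Let $b_1,\dots,b_h$ index the $h$ among them that contain the fewest collisions. Together these $h$ lines contain at most
\[
h\cdot\frac{4hT^3M}{2M/T^2}=2h^2T^5\le\frac{M}{T^2}
\]
collisions. Hence there is a set $J\subseteq J_A$ of size at least $M/T^2$ such that $(a,b_i,c)$ is not a collision for any $i$ and any $c\in J$.

For each $i$ choose $B_i\in\cB_{b_i}$ with $A(b_i,Z)=B_i(a,Z)$. Interpolating in $Y$, let $P\in\cP_h$ be the polynomial with
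\[
P(X,b_i,Z)=B_i(X,Z)\qquad\text{for }i=1,\dots,h.
\]
The polynomials $P(a,Y,Z)$ and $A(Y,Z)$ have degree less than $h$ in $Y$ and coincide at $Y=b_1,\dots,b_h$. They are therefore equal.

To see that $P\in\cL(f)$, take $c\in J$ and choose $C\in\cC_c$ with $A(Y,c)=C(a,Y)$. For every $i$,
\[
B_i(a,c)=A(b_i,c)=C(a,b_i).
\]
As $(a,b_i,c)$ is not a collision, this forces the polynomial identity $B_i(X,c)=C(X,b_i)$. Thus $P(X,Y,c)$ and $C(X,Y)$ coincide at $Y=b_1,\dots,b_h$, and so they too are equal. Since $C\in\cC_c$, the polynomial $P$ agrees with $f$ on at least a $1/T$ fraction of the plane $S^2\times\{c\}$. This holds for all $c\in J$, so the agreement of $P$ with $f$ is at least $\frac{|J|}{M}\cdot\frac1T\ge T^{-3}$, as required.

\paragraph{Counting exceptional points.} If $a$ is not crowded and $(a,b,c)$ is exceptional, then by the above the polynomial $A$ that witnesses this is not rich. By~\eqref{eq:fit}, we have $(b,c)\in I_A\times J_A$. For each of the at most $2T$ polynomials $A\in\cA_a$ that are not rich, $I_A\times J_A$ has density less than $2/T^2$ in $S^2$. Adding the crowded values of $a$, the fraction of exceptional points is at most
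\[
\frac1T+2T\cdot\frac2{T^2}=\frac5T.\qedhere
\]
\end{proof}

\end{document}
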